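\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\hh}{\mathbf h}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}

\title{The critical Ising magnetization on $\Z^2$ is $Bh^{1/15}+Dh+O(h^{23/15-\eps})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
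We show that the magnetization of the square lattice Ising model at $\beta_c$ in a small field $h>0$ satisfies
\[
\av{\sigma_0}_h=Bh^{1/15}+Dh+O(h^{23/15-\eps})
\]
for every $\eps>0$, where $D$ is the finite part of the lattice sum of the critical two-point function. Previously only the first term was known. The exponent $23/15$ is the one predicted for the next term. In particular there is no correction of order $h^{17/15}$, as had been observed numerically. The main ingredient is a second order expansion of the critical $n$-spin correlations, with an error that is polynomial in $n$.
\end{abstract}

\section{Introduction}

Let $\Lambda_N:=[-N,N]^2\cap\Z^2$ and let $\hh=(h_x)$ be a bounded non-negative field. The critical Ising model on $\Lambda_N$ gives to $\sigma\in\{-1,1\}^{\Lambda_N}$ a probability proportional to
\[
\exp\Big(\beta_c\sum_{x\sim y}\sigma_x\sigma_y+\sum_xh_x\sigma_x\Big),\qquad \beta_c=\tfrac12\log(1+\sqrt2).
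\]
These measures converge as $N\to\infty$, and $\av{\cdot}_\hh$ denotes expectation in the limit. For a constant field $h\ge0$, the limit does not depend on the boundary condition. Our subject is the behavior of $m(h):=\av{\sigma_0}_h$ as $h\searrow0$.

We identify the plane with $\mathbb C$, and write $G(A):=\av{\prod_{x\in A}\sigma_x}_0$ and $G(y):=\av{\sigma_0\sigma_y}_0$. Let $\mathcal C^2:=2^{5/24}e^{3\zeta'(-1)}$. Fix a smooth radial function $0\le\chi\le1$ that equals $1$ for $|y|\le1/2$ and $0$ for $|y|\ge1$, and put $\chi_l:=\chi(\cdot/l)$.

\begin{theorem}\label{main}
The limit
\begin{equation}\label{D}
D:=\lim_{l\to\infty}\Big(\sum_{y\in\Z^2}\chi_l(y)G(y)-\mathcal C^2\int\chi_l(y)\,|y|^{-1/4}\,dy\Big)
\end{equation}
exists. There is a constant $B>0$ such that, for every $\eps>0$, as $h\searrow0$,
\[
m(h)=Bh^{1/15}+Dh+O(h^{23/15-\eps}).
\]
The expansion may be differentiated: the $k$-th derivative of the remainder is $O(h^{23/15-k-\eps})$.
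\end{theorem}

For example, the susceptibility is $m'(h)=\frac B{15}h^{-14/15}+D+O(h^{8/15-\eps})$.

\medskip
We now describe what was known. Camia, Garban and Newman \cite{CGN} proved that $m(h)\asymp h^{1/15}$. To our knowledge the sharpest result since then is the following one, which comes with no rate of convergence.

\begin{theorem}[Camia, Jiang and Newman {\cite[Theorem 4]{CJN1}}]\label{cjn}
The ratio $m(h)/h^{1/15}$ converges to some $B\in(0,\infty)$ as $h\searrow0$.
\end{theorem}

Both results rest on the asymptotics of the two-point function, and so does ours.

\begin{theorem}[Wu, see \cite{MW}]\label{wu}
One has $G(y)\sim\mathcal C^2|y|^{-1/4}$ as $y\to\infty$ along a diagonal.
\end{theorem}

The exponents in Theorem \ref{main} are explained by the following heuristics (see \cite{CH,MBBD}). The correlation length is $\xi\approx h^{-8/15}$, and the leading term arises from about one insertion of the field per square of side $\xi$. Two insertions at bounded distance feel the lattice. This has relative weight $\xi^{-7/4}$ and produces the term $Dh$. The lattice also modifies correlations at distance $\xi$ by a relative amount $\xi^{-2}$, which could produce a term of order $h^{17/15}$. Caselle and Hasenbusch \cite{CH} found numerically that this amplitude is compatible with zero, and its vanishing is part of the conjectured absence of the operator $T\bar T$ from the model \cite{CHPV}. Finally, two nearby insertions shift the temperature. This has relative weight $\xi^{-11/4}$ and is predicted to produce a nonzero multiple of $h^{23/15}$.

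Theorem \ref{main} thus establishes the predicted expansion up to that last term. We neither prove that this term exists nor remove the $\eps$. We also do not compute $B$, for which Fateev's prediction \cite{Fat} gives $1.0589\ldots$. The constant $D$ has been evaluated numerically as $-0.104133\ldots$ \cite{KAP,ONGP}. Granting that it is nonzero, $m(h)-Bh^{1/15}$ is exactly of order $h$.

\medskip
The core of the proof is a statement at zero field. For a tuple $A=(x_1,\dots,x_n)$ of distinct points with $n$ even, and for $s\in\{\pm1\}^n$, let
\begin{equation}\label{Gc}
w_s(A):=\prod_{i<j}|x_i-x_j|^{s_is_j/2},\qquad N(A):=\sum_{s_1+\dots+s_n=0}w_s(A),\qquad G_c(A):=\mathcal C^n\sqrt{2^{-n/2}N(A)}.
\end{equation}
For fixed $n$, this is the scaling limit of $G(A)$ (Dub\'edat \cite{Dub1}; see Chelkak, Hongler and Izyurov \cite{CHI} for general domains). We need the next order, for growing $n$. From now on, $f\lesssim g$ and $f=\tO(g)$ mean $|f|\le Cn^Cg$, where $C$ depends at most on the order of the derivatives or poles involved. A length is {\bf large} if it exceeds $Cn^C$ for a big enough absolute constant $C$.

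\begin{theorem}\label{corr}
Let $r$ be the smallest distance between points of $A$. There is a smooth, symmetric, translation invariant function $S(A)$, homogeneous of degree $-2$, with
\[
S(e^{i\pi/4}A)=-S(A),\qquad |\nabla^kS|\lesssim r^{-2-k}\quad(k\ge0),
\]
such that, if $A\subset\Z^2$ and $r$ is large,
\[
G(A)=G_*(A)\big(1+\tO(r^{-3})\big),\qquad G_*:=G_c-\frac1{16}\sum_j\Delta_jG_c+S\,G_c .
\]
\end{theorem}

Here $\Delta_j$ is the Laplacian in $x_j$. The first correction in $G_*$ is a total derivative and the second is odd under a rotation. This is why there is no term of order $h^{17/15}$. For $n=2$ such expansions are known \cite{MW,AP}.

We compare correlations at neighboring sites by means of a discrete holomorphic spinor, an idea due to \cite{CHI}. Our a priori bound uses the squared observable of Smirnov \cite{Smi,CS}. The contour integrals in Lemma \ref{local} go back to Kenyon \cite{Ken}, and to \cite{Dub2,CIM} in the presence of a branch point. What is added here is a stability estimate with polynomial dependence on the number of branch points, an approximate solution that is accurate to second order, and the summation over $A$.

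\medskip
We close the introduction with the standard tools. We use the Griffiths and FKG inequalities freely. The RSW theorem of \cite{DHN} states that, in the critical FK model, open and dual crossings of a rectangle have probability bounded below in terms of the aspect ratio, uniformly in the boundary condition. Together with Theorem \ref{wu}, it gives $G(y)\asymp|y|^{-1/4}$. The same holds in any domain, with free or $+$ boundary condition, that contains a neighborhood of the segment $[0,y]$ of width comparable to $|y|$. It also gives $\av{\sigma_0}^+_{\Lambda_\ell,0}\le C\ell^{-1/8}$. By the GHS inequality \cite{GHS}, truncated two-point functions decrease with the field. Hence, as in \cite{CGN},
\begin{equation}\label{ghs}
\av{\sigma_0}^+_{\Lambda_\ell,h}\le C\ell^{-1/8}+h\sum_{y\in\Lambda_\ell}G(y)\le C\ell^{-1/8}+Ch\,\ell^{7/4}.
\end{equation}

\section{Proof of the main theorem}

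Let $h$ be small, $\tau:=\tanh h$ and $\xi:=\tau^{-8/15}$. For a weight $0<\phi<1$ on the plane, write $\phi^A:=\prod_{x\in A}\phi(x)$ and
\[
Z(\phi):=\Big\langle\prod_x(1+\phi(x)\sigma_x)\Big\rangle_0=\sum_A\phi^AG(A),\qquad Z_c(\phi):=\sum_{n\text{ even}}\frac1{n!}\int\phi^AG_c(A)\,dA .
\]
Normalizing these sums gives two laws $\PP_\phi$ and $\PP^c_\phi$ for a random finite set $A$ with $n=|A|$ points. If $\tanh h_x=\phi(x)$, then
\begin{equation}\label{dens}
\PP_\phi[x\in A]=\phi(x)\,\frac{\av{\sigma_x}_\hh-\phi(x)}{1-\phi(x)^2}.
\end{equation}
The continuum law is scale covariant: dividing lengths by $\xi$ maps $\PP^c_{\tau f(\cdot/\xi)}$ to $\PP^c_f$. We will use three statements.

\begin{lemma}\label{loc}
If $L\ge C\xi$ and $\hh\ge0$ equals $h$ on $\Lambda_L$, then $|\av{\sigma_0}_\hh/m(h)-1|\le Ce^{-cL/\xi}$.
\end{lemma}

\begin{lemma}\label{pp}
Let $\phi$ be continuous, with $0<\phi\le2\tau$ and $\phi(x)\le C\tau e^{-|x|/L}$, where $L\ge\xi$. Under both $\PP_\phi$ and $\PP^c_\phi$, one has $\E\,2^n\le\exp(CL^2/\xi^2)$, and the $k$-point correlation function is at most
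\[
C^k\prod_{i=1}^k\phi(x_i)\min(d_i,\xi)^{-1/8},\qquad d_i:=\min_{j\ne i}|x_i-x_j| .
\]
If $\phi=\tau f(\cdot/\xi)$ with $f$ fixed, then the law of $A/\xi$ under $\PP_\phi$ converges to $\PP^c_f$ as $\xi\to\infty$.
\end{lemma}

Now let $L:=\xi\log^2\xi$. Fix a smooth radial function $0<\varphi\le1$ that equals $1$ on the unit disc and $e^{-|x|}$ near infinity. Set
\[
\phi_s:=\tau\big(\varphi(\cdot/L)+s\chi_{L/2}\big),\qquad\hat\phi_s:=\phi_s-\tfrac1{16}\Delta\phi_s,\qquad|s|\le\tfrac12 .
\]
Note that $|\nabla^k\phi_s|\le C_kL^{-k}\phi_s$.

\begin{proposition}\label{comp}
The limit \eqref{D} exists. For every $\eps>0$, uniformly in $s$,
\[
f(s):=\log Z(\phi_s)-\log Z_c(\hat\phi_s)-\frac{D-1}2\int\phi_s^2=O(\xi^{-11/4+\eps}).
\]
\end{proposition}

We first deduce Theorem \ref{main}; the three statements are proved in the sections that follow. On an interval of length $t$, every smooth function satisfies
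\begin{equation}\label{LK}
|f^{(j)}|\le C_k\big(t^{-j}\sup|f|+t^{k-j}\sup|f^{(k)}|\big),\qquad j<k .
\end{equation}
The $k$-th derivative of the function $f$ above is controlled by the first $k$ moments of $n$. By Lemma \ref{pp} it is therefore at most $C_k\log^{4k}\xi$. Taking $t=\xi^{-\eps}$ and $k$ big in \eqref{LK} gives $f'(0)=O(\xi^{-11/4+2\eps})$.

Let $I:=\int\chi_{L/2}\asymp L^2$. We compute $f'(0)$ up to errors smaller than any power of $1/\xi$. By \eqref{dens} and Lemma \ref{loc}, the first term of $f$ contributes $I\tau(m(h)-\tau)/(1-\tau^2)$. The second contributes minus the expectation, under $\PP^c_{\hat\phi_0}$, of
\[
\sum_{x\in A}\big(1-\tfrac1{16}\Delta\big)\chi_{L/2}(x).
\]
The weight $\hat\phi_0$ equals $\tau$ for $|x|<L$. By Lemma \ref{pp} and scale covariance, $\PP^c_{\hat\phi_0}$ is a limit of lattice processes with finer and finer mesh. Applying \eqref{dens}, Lemma \ref{loc} and Theorem \ref{cjn} to those processes shows that its density in $|x|<L/2$ is $B\tau^{16/15}(1+O(e^{-cL/\xi}))$. Since $\int\Delta\chi_{L/2}=0$, we obtain
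\[
I\tau\Big(\frac{m(h)-\tau}{1-\tau^2}-B\tau^{1/15}-(D-1)\tau\Big)=O(\xi^{-11/4+2\eps}).
\]
Here $I\tau\ge c\,\xi^{1/8}$, $\xi^{-23/8}=\tau^{23/15}$ and $\tau=h+O(h^3)$. The expansion follows.

By the Lee--Yang theorem \cite{LY}, $m$ extends holomorphically to $\Re h>0$ with positive real part. Hence $|m^{(k)}(h)|\le C_kh^{-k}m(h)$. Applying \eqref{LK} to the remainder, with $t=h^{1+\eps}$ and $k$ big, gives the bounds on its derivatives. \qed

\section{Proof of the locality estimate}

Lemma \ref{loc} is a variant of the exponential decay of correlations proved in \cite{CJN2,KR,JK}. The first step below follows Jiang and Klausen \cite{JK}.

We work in $\Lambda_N$, with bounds uniform in $N$. Let $\hh':=h\mathbf 1_{\Lambda_L}$. It suffices to show that $\av{\sigma_0}_{\hh'}/\av{\sigma_0}_\hh$, which is at most $1$, is at least $1-Ce^{-cL/\xi}$. Indeed, this then applies to the constant field as well.

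Represent the field by a ghost vertex $\mathbf g$. Let $\mathbf n_1$ be a random current for $\hh$ with sources $0$ and $\mathbf g$, and let $\mathbf n_2$ be an independent sourceless current for $\hh'$. By the switching lemma \cite[Lemma 2.2]{ADS}, our ratio is the probability that $\mathbf n_1+\mathbf n_2$ connects $0$ to $\mathbf g$ without using a ghost edge outside $\Lambda_L$. If this fails, then $\mathbf n_1$ contains a lattice path $\gamma$ from $0$ to the complement of $\Lambda_L$, and $\mathbf n_2$ does not connect $\gamma$ to $\mathbf g$.

Fix $\gamma$, and let $\av{\cdot}'$ denote the model in which the lattice edges touching $\gamma$ are deleted. Decompose according to the union $U$ of the $\mathbf n_2$-clusters that meet $\gamma$. If $\mathbf g\notin U$, the total weight depends on $\hh'$ only through the partition function of $\Lambda_N\setminus U$. By Griffiths' inequality, turning on the field multiplies this partition function by at most $\av{e^{\hh'\cdot\sigma}}'_0$. Comparing with the same decomposition at zero field, we get
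\begin{equation}\label{ratio}
\PP[\gamma\nleftrightarrow\mathbf g\text{ in }\mathbf n_2]\le\av{e^{\hh'\cdot\sigma}}'_0\big/\av{e^{\hh'\cdot\sigma}}_0 .
\end{equation}
The right side decreases in each $h'_x\ge0$, again by Griffiths' inequality.

Let $\ell:=\lfloor\xi\rfloor$. Consider the first exit of $\gamma$ from boxes of side $2\ell$ centered at well separated points of $\gamma$. This yields $cL/\xi$ disjoint rectangles $T\subset\Lambda_L$ of size $6\ell\times\ell$, such that $\gamma$ joins the long sides of each $T$ within its middle third. In \eqref{ratio}, keep only the field in these rectangles, and turn it on in one rectangle at a time. Each step multiplies the ratio by $\av{e^{hM}}'/\av{e^{hM}}$, where $M:=\sum_{x\in T}\sigma_x$ and the expectations include the fields of the earlier steps. We claim that this factor is at most $1-c$, which proves the lemma.

By \eqref{ghs}, $\log\av{e^{hM}}\le Ch\,\xi^{15/8}\le C$. Expanding the exponential and applying Griffiths' inequality to each term gives
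\[
\av{e^{hM}}-\av{e^{hM}}'\ge\frac{h^2}2\sum_{x,y\in T}\big(\av{\sigma_x\sigma_y}-\av{\sigma_x\sigma_y}'\big).
\]
By monotonicity of the FK model, the summand is at least the FK probability that $x$ and $y$ are connected and that every connection meets $\gamma$. Let $T'$ be the concentric rectangle of size $5\ell\times\ell/2$. Take $x$ and $y$ in two small squares, of side $c\ell$, well inside the two outer thirds of $T'$. There is no field in $T$. So, whatever happens outside $T$, with probability at least $c\,\ell^{-1/4}$ the points $x,y$ are connected in $T'$ and a dual circuit in $T$ surrounds $T'$. On this event every connection meets $\gamma$. The right side above is thus at least $ch^2\xi^4\xi^{-1/4}\ge c$, as claimed. \qed

\section{Proof of the comparison of partition functions}

For a set $A$ with $n\ge4$ points, let $r\le d$ be the two smallest of its $\binom n2$ mutual distances. A function of $x-x'$ that is even is also regarded as a function of the pair $\{x,x'\}$. We need the following complement to Theorem \ref{corr}. Both are proved in Section \ref{s.corr}.

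\begin{proposition}\label{pair}
Let $P\subset A$ be a closest pair.
\begin{itemize}
\item[(a)] For $H=G$ and for $H=G_c$, one has $0\le1-H(P)H(A\setminus P)/H(A)\lesssim r/d$. The lower bound holds for every pair.
\item[(b)] If $A\subset\Z^2$ and $r$ is large, then $G_*(A)/G(A)=G_*(P)/G(P)+\tO(d^{-1}r^{-2})$.
\end{itemize}
\end{proposition}

We will also use the following consequence of \eqref{Gc}. A derivative of $G_c$ is $\lesssim G_c$ times one factor $1/d_j$ for each differentiation in $x_j$, where $d_j:=\min_{i\ne j}|x_i-x_j|$.

\medskip\noindent{\bf Proof of Lemma \ref{pp}.}
Since $G\ge0$, we have $\PP_\phi[A_0\subset A]\le\phi^{A_0}\av{\prod_{x\in A_0}\sigma_x}_\hh$. Impose $+$ spins outside disjoint boxes of radius about $\min(d_i,\xi)/4$ around the points of $A_0$. Then \eqref{ghs} gives the correlation bound. Next, $\E\,2^n\le Z(2\phi)$, and for $t\le2$ the same bound gives $\p_t\log Z(t\phi)\le C\xi^{-1/8}\sum_x\phi(x)\le CL^2/\xi^2$.

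Now let $\phi=\tau f(\cdot/\xi)$. On the event that $n\le M$, $A\subset\Lambda_{M\xi}$ and all distances exceed $\xi/M$, Theorem \ref{corr} shows that the lattice sums converge to the continuum integrals. By the bounds just proved, this event has probability close to $1$ for big $M$, uniformly in $\xi$. This gives the convergence. The bounds pass to the limit, and by scaling they hold for $\PP^c_\phi$. \qed

\medskip\noindent{\bf Proof of Proposition \ref{comp}.}
Write $\phi=\phi_s$. Fix a small $\theta>0$ and put $l:=\xi^\theta$. Call a quantity {\bf negligible} if it is $O(\xi^{-11/4+C\theta})$. All errors will be measured by
\[
e(A):=\min(1,l/d)\min(1,l/r)^2\qquad\text{for }4\le n\le\log^5\xi ,
\]
with $e:=0$ for $n\le2$ and $e:=1$ for $n>\log^5\xi$.

For every fixed $p$, the mean of $n^pe(A)$ is negligible under both $\PP_\phi$ and $\PP^c_{\hat\phi}$. Indeed, Lemma \ref{pp} disposes of $n>\log^5\xi$. For smaller $n$ we sum over the two closest pairs, which are either disjoint or share a point. Up to powers of $\log\xi$, the two cases contribute
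\[
\tau^4\xi^4\cdot l^{7/4}\cdot l\,\xi^{3/4}\qquad\text{and}\qquad\tau^3\xi^2\cdot l^{7/4}\cdot l\,\xi^{7/8}.
\]
Both equal $(l/\xi)^{11/4}$.

Next, let $k$ be an even function with $|k(y)|\le C\min(1,l/|y|)^3$. We claim that, up to negligible errors,
\begin{equation}\label{ksum}
\E_\phi\sum_{P\subset A}k(P)=\frac12\int\phi^2\sum_{y\ne0}k(y)G(y),\qquad
\E^c_{\hat\phi}\sum_{P\subset A}k(P)=\frac12\int\phi^2\int kG_c ,
\end{equation}
where $P$ runs over pairs. By Proposition \ref{pair}(a), replacing $G(A)$ by $G(P)G(A\setminus P)$ in the term of $P$ costs $\tO(e(A))G(A)$. For a closest pair this follows from the upper bound, and for any other pair from $|k(P)|\le Ce(A)$. After the replacement the expectation is
\[
\sum_P\phi^Pk(P)G(P)\,\PP_\phi[A\cap P=\emptyset],
\]
and the last probability is $1-O(\xi^{-2})$. Finally, $\sum_x\phi(x)\phi(x+y)=(1+O(|y|/L))\int\phi^2$, and $\sum_y|y||k(y)|G(y)\le Cl^3$. As $\int\phi^2\asymp\xi^{-7/4}\log^4\xi$, the first claim follows. The second is proved in the same way.

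Let $\Pi(A):=\prod_{P\subset A}(1-\chi_l(P))$ for $n\le\log^5\xi$, and $\Pi:=0$ for larger $n$. We evaluate the sum and the integral of $\phi^A\Pi G_*$, and then compare them.

\emph{The sum.} Take $k:=1-(1-\chi_l)G_*/G$, which is admissible by Theorem \ref{corr}. For $A\subset\Z^2$,
\[
\Pi G_*=G\cdot\Big(1-\sum_{P\subset A}k(P)+\tO(e(A))\Big).
\]
This is exact for $n\le2$ and trivial when $e=1$. Otherwise $d>l$, and it follows from Proposition \ref{pair}(b). By \eqref{ksum},
\begin{equation}\label{sum}
\sum_A\phi^A\Pi G_*=Z(\phi)\Big(1-\frac12\int\phi^2\sum_{y\ne0}k(y)G(y)+\text{negligible}\Big).
\end{equation}

\emph{The integral.} The function $\phi^A\Pi G_c$ is rotation invariant, so the term containing $S$ integrates to zero. We integrate the Laplacians by parts. With $k_c:=\chi_l-\frac18\Delta\chi_l$,
\[
\Big(1-\frac1{16}\sum_j\Delta_j\Big)(\phi^A\Pi)=\hat\phi^A\Big(1-\sum_{P\subset A}k_c(P)+\tO\big(e(A)+L^{-1}\mathbf 1_{r\le l}+L^{-4}\big)\Big).
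\]
The event $r\le l$ has probability $O(\xi^{-7/4+C\theta})$, so the error has negligible mean. By \eqref{ksum},
\begin{equation}\label{int}
\sum_n\frac1{n!}\int\phi^A\Pi G_*=Z_c(\hat\phi)\Big(1-\frac12\int\phi^2\int k_cG_c+\text{negligible}\Big).
\end{equation}

\emph{The comparison.} In one variable, Poisson summation gives $|\sum f-\int f|\le C_M\int|f^{(M)}|$. We apply this to one coordinate at a time. The derivatives of order $M$ of $\phi^A\Pi G_*$ are $\lesssim l^{-M}\phi^AG_c$. On their support, $\phi^AG_c$ varies by a bounded factor on unit cubes. Taking $M$ big, we find that the left sides of \eqref{sum} and \eqref{int} differ by a negligible multiple of $Z_c(\hat\phi)$. The square of $\xi^{-7/4+C\theta}$ is negligible too, so
\[
\log Z(\phi)-\log Z_c(\hat\phi)=\frac{D_l}2\int\phi^2+\text{negligible},\qquad D_l:=\sum_{y\ne0}k(y)G(y)-\int k_cG_c .
\]

It remains to identify $D_l$. For $l\le l'\le2l$, the same integration by parts and rotation show that $D_{l'}-D_l$ is the lattice sum minus the integral of $(\chi_{l'}-\chi_l)G_*$. This is $O(l^{-M})$ for every $M$, so $D_l$ converges faster than any power of $l$. Moreover,
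\[
D_l=\sum_{y\ne0}\chi_lG-\int\chi_lG_c+O(l^{-1/4}).
\]
Hence the limit \eqref{D} exists, and $D_l\to D-1$. Since $\theta$ is arbitrary, the proposition follows. \qed

\section{Proof of the correlation estimates}\label{s.corr}

Let $\p_j,\bar\p_j$ be the Wirtinger derivatives in $x_j$, and put
\[
\omega_j:=\p_j\bar\p_jG_c/G_c,\qquad\omega:=\sum_j\omega_j,\qquad R:=\log(G/G_c)+\omega/4 .
\]
We say that $A$ is {\bf $(r,d)$-separated} in either of two cases:
\begin{itemize}
\item $r=d$, and all mutual distances are at least $d$;
\item $n\ge4$, $|x_{n-1}-x_n|=r\le d/10$, and all other distances are at least $d$. We then call $\{x_{n-1},x_n\}$ the {\bf close pair}.
\end{itemize}
The next proposition describes the effect of moving one point by one diagonal step. It is proved in Section \ref{s.step}.

\begin{proposition}\label{step}
There is a smooth real $1$-form $\Theta=\sum_j\Theta_j$ on tuples of distinct points, where $\Theta_j$ is the component that moves $x_j$, with the following properties.
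\begin{itemize}
\item[(i)] It is invariant under translations and relabelings. The map $A\mapsto\lambda A$ multiplies it by $\lambda^{-2}$ if $\lambda>0$, and by $-1$ if $\lambda=e^{i\pi/4}$.
\item[(ii)] If $A$ is $(r,d)$-separated, then $|\nabla^k\Theta_1|\lesssim d^{-2}r^{-1-k}$ for all $k\ge0$.
\item[(iii)] Suppose in addition that $d$ is large, $x_1$ is a dual vertex and $x_2,\dots,x_n\in\Z^2$. Then, for $\alpha=(\pm1\pm i)/2$,
\[
R(x_1+\alpha,x_2,\dots,x_n)-R(x_1-\alpha,x_2,\dots,x_n)=\Theta_1(A;2\alpha)+\tO(d^{-2}r^{-2}).
\]
\end{itemize}
\end{proposition}

We also need a soft factorization property.

\begin{lemma}\label{fact}
Let $A=P\cup A'\subset\Z^2$, where $P$ is a pair at distance $r$. The ratio $G(A)/(G(P)G(A'))$ is at least $1$. It is bounded by an absolute constant if $\operatorname{dist}(P,A')\ge5r$. It tends to $1$ if $P$ is fixed and $\operatorname{dist}(P,A')\to\infty$.
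\end{lemma}

\noindent{\bf Proof.}
The lower bound is Griffiths' inequality. In the FK model, $G(A)$ is the probability of the increasing event $\mathcal E_A$ that each cluster contains an even number of points of $A$. Take an annulus that separates a box $U\supset P$ from $A'$, and let $q$ be the probability that it contains an open circuit around $U$. Given such a circuit, $\mathcal E_A=\mathcal E_P\cap\mathcal E_{A'}$. Moreover $\mathcal E_{A'}$ is determined by the outermost circuit and the edges outside it. FKG and the Markov property give
\[
q\,G(A)\le\Big\langle\prod_{x\in P}\sigma_x\Big\rangle^+_{U,0}\,G(A').
\]
For the second claim, take an annulus at scale $r$ and use RSW. For the third, let $U$ and the modulus of the annulus both grow. \qed

\medskip
The continuum analog is explicit. For $P=\{x,x'\}$, splitting \eqref{Gc} according to the signs of $x$ and $x'$ gives
\begin{equation}\label{Q}
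\Big(\frac{G_c(A)}{G_c(P)G_c(A')}\Big)^2=Q_0+rQ_1,
\end{equation}
where, with products over $x_j\in A'$,
\[
Q_0:=\sum_{\sum s_j=0}\frac{w_s(A')}{N(A')}\prod_j\Big|\frac{x-x_j}{x'-x_j}\Big|^{s_j/2},\qquad
Q_1:=\sum_{\sum s_j=-2}\frac{w_s(A')}{N(A')}\prod_j|(x-x_j)(x'-x_j)|^{s_j/2}.
\]
The symmetry $s\mapsto-s$ shows that $Q_0\ge1$. The function $Q_1$ is homogeneous of degree $-1$.

\medskip\noindent{\bf Proof of Theorem \ref{corr}.}
Two lattice tuples are in the same \emph{class} if corresponding points have the same parity. A polygonal path between two such tuples can be followed at bounded distance by diagonal steps. Suppose that it stays $(r,d)$-separated with $d$ large, and does not move the close pair. By (ii) and (iii), the increment of $R$ along it equals $\int\Theta$, up to an error $\tO(d^{-2}r^{-2})$ per unit length.

Apply this to a loop dilated by $t\to\infty$. We get $t^{-2}\oint\Theta=O(t^{-3})$, so $\Theta$ is exact. By (i) it has a unique primitive $S$ that is homogeneous of degree $-2$, and $S$ has the required symmetries.

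We now send $A$ to infinity. Let the real and imaginary parts of $y_j$ be the ranks of $\Re x_j$ and $\Im x_j$ among the $n$ points, with ties broken arbitrarily. The \emph{escape path} is $A(t):=(x_j+ty_j)_j$, and we evaluate $R$ at even integer times. It has speed $\lesssim1$, and its mutual distances are at least $\max(r,t)$. Also $S(A(t))\to0$ by homogeneity. Integrating (ii) along this path gives $|S(A)|\lesssim r^{-2}$. The bounds on the derivatives of $S$ are (ii) itself.

In the same way, $R-S$ has a limit $\kappa$ along the escape path, and
\begin{equation}\label{RS}
R(A)-S(A)=\kappa+\tO(r^{-3}).
\end{equation}
Two escape paths in the same class can be joined at time $t$ with an error $O(t^{-3})$. So $\kappa$ depends only on the class.

We show by induction on $n$ that $\kappa=0$. For $n=2$ this follows from Theorem \ref{wu} and the monotonicity of $G(y)$ in each coordinate \cite{MMS}. For $n\ge4$, take $A=P\cup tA'$ in the given class, with $0\notin A'$ and $t\to\infty$ odd. By Lemma \ref{fact}, \eqref{Q} and the induction hypothesis, $(G/G_c)(A)\to(G/G_c)(P)$. Letting the distance within $P$ grow gives $\kappa=0$.

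Finally, put $T:=S-\omega/4=\tO(r^{-2})$. Then $G_*=G_c(1+T)$ and
\begin{equation}\label{logG}
\log(G/G_*)=(R-S)+T-\log(1+T).
\end{equation}
The theorem now follows from \eqref{RS}. \qed

\medskip\noindent{\bf Proof of Proposition \ref{pair}.}
The lower bounds in (a) were noted above. If $r>d/(10n)$, the upper bound in (a) is trivial and (b) follows from Theorem \ref{corr}. So assume $r\le d/(10n)$, and let $A':=A\setminus P$.

By Theorem \ref{corr}, the bound in Lemma \ref{fact} also holds for $G_c$. Moving $x'$ to distance $d/(10n)$ from $x$ changes $Q_1$ by a bounded factor, and in that position \eqref{Q} is bounded. Hence $Q_1\lesssim1/d$. Also $Q_0=1+\tO(r/d)$, and each differentiation of $Q_0$ or $Q_1$ costs a factor $\lesssim1/d$. This proves (a) for $G_c$, and gives
\begin{equation}\label{om}
\omega(A)=\omega(P)+\tO(d^{-1}r^{-1}).
\end{equation}

Now let $A\subset\Z^2$. We may assume that $d$ is large, since otherwise there is nothing to prove. Run the escape path with $P$ counted as a single point, and translate it so that $P$ stays fixed. Then $A(t)$ is $(r,(d+t)/3)$-separated. By Lemma \ref{fact}, \eqref{Q}, \eqref{om} and Theorem \ref{corr}, $R(A(t))\to R(P)$. By (ii), $S(A(t))$ has a limit $S_\infty=S(A)+\tO(d^{-1}r^{-1})$. Summing the errors along the path gives
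\[
R(A)-S(A)=R(P)-S_\infty+\tO(d^{-1}r^{-2}).
\]
Apply this to $kA$ with $k\to\infty$, and use \eqref{RS} for $kA$ and $kP$. We get $k^{-2}(S(P)-S_\infty)=O(k^{-3})$, so $S_\infty=S(P)$. Therefore
\[
(R-S)(A)=(R-S)(P)+\tO(d^{-1}r^{-2}),\qquad T(A)=T(P)+\tO(d^{-1}r^{-1}).
\]
With \eqref{logG}, this proves (b). It also shows that $\log(G/G_c)$ takes the same value at $A$ and at $P$ up to $\tO(1/d)$. Its value at $A'$ is $\tO(d^{-2})$. So (a) for $G$ follows from (a) for $G_c$. \qed

\section{Proof of the one-step estimate}\label{s.step}

The two correlations in Proposition \ref{step}(iii) are values of one discrete holomorphic spinor. We will approximate this spinor to second order, and evaluate the error by pairing it with an approximate dual solution.

Fix an $(r,d)$-separated tuple $A$. Let $\rho_j:=r$ for the points of the close pair, and $\rho_j:=d$ for the others. Put
\[
\delta(z):=\min_j|z-x_j|,\qquad\rho(z):=\min_j(|z-x_j|+\rho_j)\ge\delta(z)+r .
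\]
In this section $\chi_j(z):=\chi(4(z-x_j)/\rho_j)$.

\paragraph{Holomorphic spinors.}
Let $p_k(z):=z^{k-1/2}/\Gamma(k+\frac12)$, so that $p_k'=p_{k-1}$. A \emph{holomorphic spinor} is a function $U=q(z)\prod_j(z-x_j)^{-m-1/2}$ that is $O(1/z)$ at infinity, where $q$ is a polynomial and $m\ge0$. Near $x_j$, write $U=\sum_{k\ge-m}b_{j,k}\,p_k(z-x_j)$. The residue theorem for a product $UV$ reads
\begin{equation}\label{res}
\sum_j\sum_k(-1)^kb_{j,k}(U)\,b_{j,-k}(V)=0 .
\end{equation}
The \emph{singular data} of $U$ are the numbers $\Re b_{j,0}$ and $b_{j,k}$ with $k<0$. We measure them by
\[
\|U\|:=\max_j\rho_j^{-1/2}\Big(|\Re b_{j,0}|+\sum_{k\ge1}\rho_j^{-k}|b_{j,-k}|\Big).
\]

\begin{lemma}\label{max}
Any singular data belong to exactly one holomorphic spinor $U$. Moreover $|U(z)|\lesssim\|U\|$ whenever $|z-x_j|\ge\rho_j/20$ for all $j$.
\end{lemma}

\noindent{\bf Proof.}
Let $a$ be defined like $\|U\|$, but without the factor $\rho_j^{-1/2}$. Let $M:=\max_j\rho_j^{1/2}\max_{|z-x_j|=\rho_j/4}|U|$, so that $|b_{j,k}|\le C_kM\rho_j^{-k}$. The real part of \eqref{res} with $V=U$ gives $\sum_j|b_{j,0}|^2\le CnaM$. The rational function $U^2$ is the sum of its principal parts, and each term of these other than $b_{j,0}^2/(\pi(z-x_j))$ contains a coefficient with $k<0$. Hence $|U|^2\le CnaM/\delta$ in the stated region. This gives $M\le Cna$, and then
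\begin{equation}\label{crude}
|U|\le Cna\,\delta^{-1/2}.
\end{equation}
So the singular data determine $U$. Spinors and data both have real dimension $n(2m+1)$, so all data occur.

If there is no close pair, \eqref{crude} is the required bound. Otherwise, split $U$ according to whether its data sit at the close pair $\{x,x'\}$ or elsewhere. For the first part, \eqref{crude} suffices. For the second part, it suffices outside the disc $|z-x|<d/2$. In that disc, $g:=U\sqrt{(z-x)(z-x')}$ is holomorphic and $|g|\lesssim d\|U\|$. The coefficients $b_{j,0}$ at $x$ and $x'$ are imaginary, so $g(x)$ and $g(x')$ are orthogonal vectors of the plane. Hence $|g(x)|\le|g(x)-g(x')|\lesssim r\|U\|$. It follows that $|g(z)|\lesssim(|z-x|+r)\|U\|$, which gives the bound. \qed

\medskip
By Cauchy's estimates,
\begin{equation}\label{cauchy}
|b_{j,k}|\lesssim\|U\|\rho_j^{1/2-k},\qquad|U^{(k)}|\lesssim\|U\|\rho^{-k}\quad\text{outside the discs }|z-x_j|<\rho_j/10 .
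\end{equation}
If $U$ depends on $A$, let $\nabla_e:=e\p_j+\bar e\bar\p_j$ be the derivative in the position of $x_j$ along $e$. The coefficients of $\nabla_eU$ are $\nabla_eb_{j,k}-e\,b_{j,k+1}$ at $x_j$, and $\nabla_eb_{i,k}$ at the other points. So if the singular data of $U$ do not depend on $A$, then by induction its derivatives of order $k$ in $A$ have norm $\lesssim r^{-k}\|U\|$.

Let $F$ be the spinor whose only nonzero datum is $\Re b_{1,0}=1$. Let $Y$ be the spinor whose only nonzero datum is $b_{1,-1}=-2i\alpha$. Thus $\|F\|=d^{-1/2}$ and $\|Y\|\asymp d^{-3/2}$.

\begin{lemma}\label{coef}
The coefficients $B_{j,k}$ of $G_cF$ satisfy $B_{1,0}=G_c$, $B_{1,2}=2\p_1^2G_c$, and $B_{j,1}=2\p_jB_{j,0}$ for all $j$.
\end{lemma}

\noindent{\bf Proof.}
We claim that
\[
F(z)=\frac{2p_0(z-x_1)}{N(A)}\sum_{s_1=1,\ \sum s_j=0}w_s(A)\prod_{j\ge2}\Big(\frac{z-x_j}{x_1-x_j}\Big)^{s_j/2}.
\]
The right side is a spinor with $m=0$ and $b_{1,0}=1$. At $x_k$ with $k\ne1$, only terms with $s_k=-1$ are singular. Their coefficient is an imaginary multiple of
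\[
\sum_sw_s(A\setminus\{x_1,x_k\})\prod_{j\ne1,k}\zeta_j^{s_j},
\]
where $|\zeta_j|=1$ and the remaining signs add up to zero. This sum is real by the symmetry $s\mapsto-s$, which proves the claim. Expanding at $x_1$ gives $B_{1,0}=G_c$ and $B_{1,1}=2\p_1G_c$.

Apply \eqref{res} with $U=V=\nabla_e(G_cF)$, differentiating in $x_1$. The contributions of the other points are real. The coefficient $\nabla_eG_c-eB_{1,1}$ is imaginary, so its square is real. What remains is $\Im\big(e^2(2\p_1^2G_c-B_{1,2})\big)=0$ for all $e$. This determines $B_{1,2}$.

For $j\ne1$, let $F_j$ be the analog of $F$ with $x_j$ in place of $x_1$. Applying \eqref{res} to $G_cF$ and $F_j$ gives $G_c\,b_{1,0}(F_j)=-B_{j,0}$. Applying it to $\nabla_e(G_cF)$ and $F_j$, now differentiating in $x_j$, gives
\[
\Im\big(\nabla_eB_{j,0}-eB_{j,1}+B_{j,0}\,(e\p_j-\bar e\bar\p_j)\log G_c\big)=0 .
\]
Since $B_{j,0}$ is imaginary, the last term is real and $\Im\nabla_eB_{j,0}=\Im(2e\,\p_jB_{j,0})$. Hence $B_{j,1}=2\p_jB_{j,0}$. \qed

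\medskip
From now on $b_{j,k}$ denotes the coefficients of $F$. We define
\begin{equation}\label{Theta}
\Theta_1(A;2\alpha):=-\Re(\bar\alpha\,t)-\frac\pi{24}\Im\sum_j\bar x_j\Res_{x_j}(YF'''),\qquad t:=\frac{b_{1,3}}4-\frac{\p_1^3G_c}{3G_c}.
\end{equation}
This is real-linear in $\alpha\in\mathbb C$, and the other $\Theta_j$ are obtained by relabeling. Under $(A,\alpha)\mapsto(\lambda A,\lambda\alpha)$, a spinor becomes $\lambda^{-1/2}U(z/\lambda)$. So both $\bar\alpha t$ and the sum of residues are multiplied by $\bar\lambda\lambda^{-3}$. This proves (i).

For a rational function $f=O(z^{-3})$ with poles in $A$, Stokes' formula gives
\begin{equation}\label{stokes}
\int f\cdot\Big(1-\bar\p\sum_j\chi_j\,\overline{(z-x_j)}\Big)=-\pi\sum_j\bar x_j\Res_{x_j}f .
\end{equation}
The integrand vanishes in the discs $|z-x_j|<\rho_j/8$. So by \eqref{cauchy}, the sum in \eqref{Theta} is $\lesssim d^{-2}\int\rho^{-3}\lesssim d^{-2}r^{-1}$. Each derivative in $A$ that falls on $YF'''$ costs a factor $\lesssim1/r$. One that falls on $\bar x_j$ leaves a single residue, which is $\lesssim d^{-2}r^{-2}$. Since $|\nabla^kt|\lesssim d^{-3}r^{-k}$, this proves (ii).

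For (iii) we need a corrected spinor. With $\omega':=\omega-\omega_1$, let
\[
\hat F:=F-\frac1{4G_c}\sum_j\p_j\bar\p_j(G_cF)+\frac{\omega'}4F .
\]
At $x_j$, the operator $\p_j\bar\p_j$ replaces $B_{j,k}$ by $\p_j\bar\p_jB_{j,k}-\bar\p_jB_{j,k+1}$. Put $\varsigma_1:=1$ and $\varsigma_j:=-1$ for $j\ne1$. By Lemma \ref{coef}, the coefficients of $\hat F$ vanish for $k<-1$, the coefficient $\hat b_{j,0}$ is imaginary for $j\ne1$, and
\begin{equation}\label{hat}
\hat b_{j,-1}=\tfrac18\varsigma_j\overline{b_{j,1}},\qquad\hat b_{1,0}=1+\tfrac14\omega_1,\qquad\hat b_{1,1}=2\p_1\log G_c-\tfrac12\p_1\omega' .
\end{equation}
In particular $\|\hat F-F\|\lesssim d^{-1/2}r^{-2}$.

\paragraph{Lattice spinors.}
Assume now the hypotheses of (iii). A \emph{corner} is a pair $c=(u,v)$, where $u\in\Z^2$, $v$ is a dual vertex, and $\alpha_c:=u-v$ is one of $(\pm1\pm i)/2$. We identify $c$ with $(u+v)/2$. The corners form a square grid of mesh $1/2$. Its faces are centered at primal vertices, at dual vertices, or at midpoints of edges; faces of the last kind are called \emph{quads}. We color the corners according to the value of $\alpha_c^2=\pm i/2$, so that neighbors have different colors. Let $c_\pm:=(x_1\pm\alpha,x_1)$, and call their color black.

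The root $\eta_c:=\alpha_c^{1/2}$, continued along the grid by rotations of $\pm\pi/4$, changes sign around every face. A \emph{lattice spinor} is a real function on a double cover of the grid, with opposite values on the two sheets, that changes sign around every face except those centered at the points of $A$. For a holomorphic spinor $U$, an example is
\[
\D U(c):=\Re\big[\eta_c\big(U(c)+\tfrac18\alpha_c^2U''(c)\big)\big].
\]
Near $x_1$ we use the sheet on which $\eta_{c_\pm}(c_\pm-x_1)^{-1/2}=\sqrt2$.

Let $\mu$ denote the disorder operator. The Kadanoff--Ceva correlator
\[
X(u,v):=\av{\mu_v\sigma_u\,\mu_{x_1}\sigma_{x_2}\cdots\sigma_{x_n}}_0
\]
is a lattice spinor. It satisfies the \emph{propagation equation}
\begin{equation}\label{prop}
\sqrt2\,X(c)=X(c')+X(c'')
\end{equation}
whenever $c',c,c''$ are consecutive corners around a quad; see \cite[Section 2.3]{CHM}. Its values at $c_\pm$ are $G(x_1\pm\alpha,x_2,\dots,x_n)$.

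Each corner $c=(u,v)$ belongs to two quads. Let $\K X(c)$ be the value of $X(c')+X(c'')$ in the quad to the left of the segment from $u$ to $v$, minus its value in the other quad. The operator $\K$ is antisymmetric and exchanges the colors, and \eqref{prop} implies $\K X=0$.

It follows that, far from $A$, the function $\eta X$ is single-valued and discrete harmonic on each of the four translates of $\Z^2$ in the grid \cite[Section 2.4]{CHM}. Also $|X|\le\av{\mu_v\mu_{x_1}}_0\to0$ by duality. Hence $X=O(1/|c|)$.

With $\zeta:=(1+i)\alpha_c/2$, the definition of $\K$ gives
\[
\K(\eta f)(c)=-e^{-i\pi/4}\eta_c\sum_{k=0}^3i^kf(c+i^k\zeta).
\]
Taylor expansion then yields
\begin{equation}\label{K}
\K(\eta f)=2i\bar\eta\,\big(\bar\p f+\tfrac1{24}\p^3f+\tfrac18\p\bar\p^2f\big)+O(\sup|\nabla^5f|),
\end{equation}
where the supremum is over a neighborhood of $c$. There are two corners of each color per unit area, and $\eta^2$ alternates in sign among them. Therefore
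\begin{equation}\label{riem}
\sum_{c\text{ of one color}}\Re(\eta f)\Re(2i\bar\eta g)=-\sqrt2\,\Im\int fg+O\Big(\int|\nabla f||g|+|f||\nabla g|\Big).
\end{equation}

The next lemma is the stability estimate.

\begin{lemma}\label{stab}
Let $W$ be a lattice spinor on the black corners, with $W=O(1/|c|)$ and $W(c_+)+W(c_-)=0$. If $|\K W|\le a\rho^{-3}$, then
\[
\Sigma:=\sum|W|\rho^{-3}\lesssim a\,r^{-3}.
\]
\end{lemma}

\noindent{\bf Proof.}
In each quad, extend $W$ from its two black corners to the unique solution of \eqref{prop}. A white corner thus receives two values, which differ by $|\K W|/\sqrt2$. On the dual edge $vv'$ of a quad, define the flow
\[
V(v\to v'):=W(u,v')^2-W(u,v)^2 .
\]
By \eqref{prop}, it is the same for both primal vertices $u$ of the quad. In what follows, ``error'' means a term bounded locally by $C|\K W||W|$. All errors together add up to at most $Ca\Sigma$.

The circulation of $V$ around a primal vertex telescopes, so it is an error. Let $W_1,\dots,W_4$ be the consecutive values around a dual vertex $v$, and let $W_5$ be the value after a full turn. By \eqref{prop}, up to errors, the four outgoing values of $V$ are
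\begin{equation}\label{flow}
W_k^2+W_{k+1}^2-2\sqrt2\,W_kW_{k+1},\qquad k=1,\dots,4 .
\end{equation}
If $v\ne x_1$, then $W_5=-W_1$, which implies $\sum W_kW_{k+1}\le2^{-1/2}\sum W_k^2$. If $v=x_1$, then $W_5=W_1$ and $\sum W_kW_{k+1}=(W_1+W_3)(W_2+W_4)=0$. In both cases the divergence of $V$ is non-negative up to an error.

If all four expressions \eqref{flow} vanish, then $W_1,\dots,W_5$ all have the same sign. In both cases this forces them to be zero. By homogeneity, $\sum W_k^2\le C\sum_{v'}|V(v\to v')|$ up to an error.

Since $V=O(|z|^{-2})$, its total divergence is zero. So its divergence and its circulation both have $\ell^1$ norm at most $Ca\Sigma$. A flow that vanishes at infinity is recovered from these by convolution with gradients of the lattice potential kernel, and such gradients are $O(1/(1+|z|))$. Hence, for every disc of radius $\ell\ge1$,
\[
\sum_{\text{disc}}|V|\le Ca\Sigma\,\ell,\qquad\text{and therefore}\qquad\sum_{\text{disc}}W^2\le Ca\Sigma\,\ell .
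\]
Now use $\rho^{-3}\le\sum_j(|z-x_j|+r)^{-3}$, and apply Cauchy--Schwarz on dyadic discs around each $x_j$. This gives $\Sigma\le Cn(a\Sigma)^{1/2}r^{-3/2}$. \qed

\medskip
We also need exact solutions with a single branch point.

\begin{lemma}\label{local}
Let $o$ be a vertex, and put $z:=c-o$. Let $\varsigma:=1$ if $o$ is dual and $\varsigma:=-1$ if $o$ is primal. For each $k\ge0$ there is a complex solution $g_k$ of \eqref{prop}, a spinor for $A=\{o\}$, that equals $\eta_cz^{k-1/2}$ at the four corners of $o$. For $b\in\mathbb C$ and $U:=b\,p_k+\varsigma\,8^{-k}\bar b\,p_{-k}$, it satisfies
\[
\Re(b\,g_k)=\D U-\Re\big(\tfrac1{24}\eta\,\bar z\,U'''\big)+O(|b||z|^{k-9/2}).
\]
\end{lemma}

\noindent{\bf Proof.}
Define $e_\lambda$ on the primal and dual vertices by $e_\lambda(o):=1$ and
\[
e_\lambda(y+a):=e_\lambda(y)\,\frac{1+\lambda a/2}{1-\lambda a/2},\qquad a=\frac{\pm1\pm i}2 .
\]
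For $c=(u,v)$, put $E_\lambda(c):=\eta_c\,e_\lambda(v)/(1-\lambda\alpha_c/2)$. Substitution shows that $E_\lambda$ satisfies \eqref{prop}. Its poles in $\lambda$ are the points $2/a$ with $\Re(z/a)>0$. Let
\[
g_k(c):=\frac1{2\pi i}\oint\lambda^{-k-1/2}E_\lambda(c)\,d\lambda ,
\]
where the plane is cut along $-\bar z\,\mathbb R_+$ and the contour goes clockwise around the poles. The corners of one quad can share a cut, so $g_k$ satisfies \eqref{prop}. The cut makes a full turn when $c$ goes around $o$, which gives the right branching. At the corners of $o$ we have $E_\lambda=\eta_c/(1-\lambda z)$, which gives the stated values.

Deform the contour onto the two sides of the cut, with small loops around $0$ and $\infty$. Split it at $|\lambda|=\sqrt8$, and call the inner part $g_k^0$; this makes sense for all $k\in\Z$. The identity $E_{8/\bar\lambda}=-\varsigma\,8^{-1/2}\bar\lambda\,\overline{E_\lambda}$ shows that the outer part is $\varsigma\,8^{-k}\overline{g^0_{-k}}$.

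On the inner part of the cut, $|E_\lambda|\le Ce^{-c|\lambda z|}$. For $|\lambda|\le|z|^{-1/2}$, using $a^3=-\bar a/2$,
\[
E_\lambda=\eta_c\,e^{\lambda z}\Big(1+\tfrac18\lambda^2\alpha_c^2-\tfrac1{24}\lambda^3\bar z+O\big(|\lambda|^4(1+|\lambda z|)^2\big)\Big).
\]
Take the loop around $0$ of radius $1/|z|$. Hankel's formula for $1/\Gamma$ gives
\[
g_k^0=\eta_c\big(p_k+\tfrac18\alpha_c^2p_k''-\tfrac1{24}\bar z\,p_k'''\big)+O(|z|^{k-9/2}),
\]
and the lemma follows. \qed

\paragraph{Proof of Proposition \ref{step}(iii).}
\emph{The approximate solution.} With $p_k$ and $g_k$ centered at $x_j$, let
\[
L_j:=\sum_{k=0}^4b_{j,k}p_k,\qquad\hat L_j:=\sum_{k=-1}^4\hat b_{j,k}p_k,\qquad J_j:=\Re\Big(\tfrac12\hat b_{j,0}g_0+\sum_{k=1}^4\hat b_{j,k}g_k\Big)-\D\hat L_j .
\]
On the black corners, set $\tilde X:=\D\hat F+\sum_j\chi_jJ_j$. Also put
\[
\Omega:=\tfrac1{24}\Big(F'''-\bar\p\sum_j\chi_j\,\overline{(z-x_j)}\,L_j'''\Big),\qquad\Omega_*:=d^{-1/2}\rho^{-3}(\delta/\rho)^{3/2}.
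\]
By \eqref{cauchy}, $|\Omega|+\delta|\nabla\Omega|\lesssim\Omega_*$. We claim that
\begin{equation}\label{KX}
\K\tilde X=\Re(2i\bar\eta\,\Omega)+\tO\big(\Omega_*(\delta^{-1}+r^{-1})\big).
\end{equation}
Since $\K g_k=0$,
\[
\K\tilde X=\K\D\hat F-\sum_j\chi_j\K\D\hat L_j+\sum_j[\K,\chi_j]J_j .
\]
Where $\chi_j=1$, the first two terms combine into $\K\D(\hat F-\hat L_j)$, and $|\hat F-\hat L_j|\lesssim d^{-1/2}(\delta/\rho)^{9/2}$. The commutator is supported where $\delta\asymp\rho\asymp\rho_j$. There, by \eqref{hat}, the term $\hat b_{j,-1}p_{-1}$ cancels the multiple of $p_{-1}$ that Lemma \ref{local} attaches to $g_1$, to leading order. Thus
\[
J_j=-\Re\big(\tfrac1{24}\eta\,\overline{(z-x_j)}\,L_j'''\big)+\tO(d^{-1/2}\rho^{-2}r^{-2}).
\]
Now \eqref{K} gives \eqref{KX}, since replacing $\hat F$ by $F$ costs $\tO(\Omega_*r^{-2})$. At bounded distance from $A$ we do not expand. There $|\K\tilde X|\lesssim\Omega_*$ directly, and this is within the error.

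\emph{Its values at $c_\pm$.} By Lemma \ref{local},
\[
\sqrt2\,\tilde X(c_\pm)=\hat b_{1,0}+2\Re\sum_{k=1}^4\hat b_{1,k}(\pm\alpha/2)^k+\tO(d^{-5}).
\]
We insert \eqref{hat}, Lemma \ref{coef}, and the bounds $|\hat b_{1,k}-b_{1,k}|\lesssim d^{-k}r^{-2}$. Let $\nabla_\alpha$ act on $x_1$. Up to $\tO(d^{-2}r^{-2})$, the right side is
\[
1+\frac{\omega_1}4\pm\frac{\nabla_\alpha G_c}{G_c}+\frac{\Re(\alpha^2\p_1^2G_c)}{G_c}\mp\frac{\nabla_\alpha\omega'}4\pm\frac{\Re(\alpha^3b_{1,3})}4 .
\]
On the other hand $|\alpha|^2=\frac12$. So Taylor's formula shows that the value of $(1-\frac14\p_1\bar\p_1)G_c$ at $x_1\pm\alpha$, divided by $G_c(A)$, is
\[
1+\frac{\omega_1}4\pm\frac{\nabla_\alpha G_c}{G_c}+\frac{\Re(\alpha^2\p_1^2G_c)}{G_c}\pm\frac{\Re(\alpha^3\p_1^3G_c)}{3G_c}+\tO(d^{-4}).
\]
We take logarithms, and use $|\nabla_1^k\omega'|\lesssim d^{-k}r^{-2}$ and $\alpha^3=-\bar\alpha/2$. The result is
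\begin{equation}\label{Xt}
\log\frac{\tilde X(c_+)}{\tilde X(c_-)}=\Big[\log G_c-\frac\omega4\Big]_{x_1-\alpha}^{x_1+\alpha}-\Re(\bar\alpha\,t)+\tO(d^{-2}r^{-2}).
\end{equation}

\emph{The dual solution.} Let $f_\pm$ be the restriction to the white corners of $\Re(\frac i2g_0)$, with $g_0$ centered at the primal vertex $x_1\pm\alpha$. Moving the branch point from $x_1\pm\alpha$ to $x_1$ only changes the signs carried by the two grid edges at $c_\pm$ that lie in one quad. So we may regard $f_\pm$ as a spinor branching at $x_1$, and then $\K f_\pm$ is a multiple of $\mathbf 1_{c_\pm}$. To find this multiple, test against $\chi(z/\ell)\Re g_0$, with $z$ and $g_0$ centered at $x_1$, and let $\ell\to\infty$. By antisymmetry, \eqref{K} and \eqref{riem}, the pairing tends to $-2\sqrt2$. As $g_0(c_\pm)=\sqrt2$, we get
\[
\K f_\pm=-2\cdot\mathbf 1_{c_\pm}.
\]

Write $b_{1,0}(Y)=i\nu$, where $\nu$ is real and $|\nu|\lesssim1/d$. Define $\tilde Y$ on the white corners from $Y$, in the same way as $\tilde X$ was defined from $\hat F$, with one change. At $x_1$, the term containing $g_0$ is replaced by $(1+\frac\nu2)f_+-(1-\frac\nu2)f_-$. By Lemma \ref{local}, this function equals
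\[
\D(-2i\alpha\,p_{-1}+i\nu\,p_0)+O(\delta^{-7/2}+|\nu|\delta^{-5/2}).
\]
Let $Y_*:=d^{-3/2}(\rho/\delta)^{3/2}$. Then $|Y|+\delta|\nabla Y|\lesssim Y_*$ and $\tilde Y=\Re(\eta Y)+\tO(Y_*/\delta)$. The analogs of the $J_j$ are $\tO(d^{-3/2}\rho^{-2})$ on the supports of the commutators. So the argument that gave \eqref{KX} yields
\begin{equation}\label{KY}
\K\tilde Y=-(2+\nu)\mathbf 1_{c_+}+(2-\nu)\mathbf 1_{c_-}+\tO(d^{-3/2}\rho^{-3}).
\end{equation}

\emph{The pairing.} Multiply $X$ by the positive constant for which $W:=X-\tilde X$ satisfies $W(c_+)+W(c_-)=0$. By \eqref{KX} and Lemma \ref{stab}, $\sum|W|\rho^{-3}\lesssim d^{-1/2}r^{-3}$. Both $W$ and $\tilde Y$ are $O(1/|c|)$, so we may sum by parts. With \eqref{KY}, this gives
\[
-4W(c_+)+\tO(d^{-2}r^{-3})=\sum W\,\K\tilde Y=-\sum\tilde Y\,\K W=\sum\tilde Y\,\K\tilde X .
\]
Now $Y_*\Omega_*=d^{-2}\rho^{-3}$ and $\sum\rho^{-3}(\delta^{-1}+r^{-1})\lesssim r^{-2}$. By \eqref{KX} and \eqref{riem},
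\[
\sum\tilde Y\,\K\tilde X=-\sqrt2\,\Im\int Y\Omega+\tO(d^{-2}r^{-2}).
\]
In particular $W(c_+)=\tO(d^{-2}r^{-1})$. As in \eqref{stokes}, Stokes' formula gives $\int Y\Omega=-\frac\pi{24}\sum_j\bar x_j\Res_{x_j}(YF''')$. Since $\sqrt2\,\tilde X(c_\pm)=1+\tO(1/d)$, we conclude that
\[
\log\frac{X(c_+)}{X(c_-)}=\log\frac{\tilde X(c_+)}{\tilde X(c_-)}-\frac\pi{24}\Im\sum_j\bar x_j\Res_{x_j}(YF''')+\tO(d^{-2}r^{-2}).
\]
Together with \eqref{Xt} and \eqref{Theta}, this is (iii). \qed

\begin{remark}
For $n=2$, formula \eqref{Theta} integrates to $S(y)=\frac3{128}|y|^{-2}\cos4\vartheta$, where $\vartheta=\arg y$. Theorem \ref{corr} then reads
\[
G(y)=\mathcal C^2|y|^{-1/4}\Big(1+\frac{3\cos4\vartheta-1}{128\,|y|^2}+O(|y|^{-3})\Big).
\]
This agrees with the classical correction factors $1+\frac1{64k^2}$ at $(k,0)$ and $1-\frac1{64k^2}$ at $(k,k)$ \cite{MW}.
\end{remark}

\end{document}
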